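\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\usepackage[a4paper,margin=1.2in]{geometry}

\title[Subvarieties of General Hypersurfaces]{Subvarieties of General Hypersurfaces:\\
General Type and Inseparable Covers\\
in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\op}{\operatorname}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
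\newtheorem{question}[thm]{Question}

\begin{document}

\begin{abstract}
Ein proved that every subvariety of a very general complex hypersurface of large degree is of general type. We prove this in every characteristic, and for a Zariski open set of hypersurfaces. The ambient space can be any smooth projective variety of dimension $n$, and degree $2(n+1)^6$ suffices.

In positive characteristic, general type can be lost on an inseparable cover. We show that this never happens here: every variety with a generically finite map to the hypersurface, separable or not, is of general type. We also prove the logarithmic statement for the complement. The proof uses divided power differential operators, and it needs neither generic smoothness nor resolution of singularities.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A hypersurface is the set of solutions of one polynomial equation. If the equation is general and its degree is high, then one expects the hypersurface to contain nothing simple: no rational curves, no abelian varieties, no K3 surfaces. The canonical divisor makes this precise.

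\begin{defin}[General Type]
A variety is \emph{of general type} if the canonical divisor of each of its normal projective birational models is big.
\end{defin}

Over the complex numbers, Ein \cite{Ein88,Ein91} showed that all subvarieties of a very general hypersurface of large degree are of general type. This property is Lang's algebraic counterpart of hyperbolicity \cite{Lang}. The proof moves a subvariety together with the equation and applies generic smoothness to the resulting family. That step is not available in characteristic $p>0$.

\begin{question}\label{the problem}
Let the characteristic be positive. Is every subvariety of a general hypersurface of large degree of general type?
\end{question}

There is a second difficulty. For odd $p$, the Fermat surface of degree $p^e+1$ is unirational \cite{Shioda}, although its canonical divisor is ample once $p^e>3$. So a variety of general type can be covered inseparably by a rational one, and a satisfactory answer should control inseparable covers too. We give such an answer.

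\begin{thm}[Main Theorem]\label{main}
Let $k$ be an algebraically closed field of any characteristic. Let $V\subset\PP^N_k$ be a smooth projective variety of dimension $n\ge2$. Let
\[
d\ge 2(n+1)^6.
\]

Then there is a dense Zariski open set of forms $F$ of degree $d$ for which $X=V\cap\{F=0\}$ has the following property. Let $Y$ be a normal projective variety of positive dimension, and let $f:Y\to V$ be a generically finite morphism, separable or not.
\begin{enumerate}
\item If $f(Y)\subset X$, then $K_Y$ is big.
\item If $f(Y)\not\subset X$, then $K_Y+f^{-1}(X)_{\mathrm{red}}$ is big.
\end{enumerate}
For separable morphisms $f$, the bound $d\ge3(n+1)^5$ is enough.
\end{thm}

Since the condition on $F$ is Zariski open, the theorem also applies over $\overline{\mathbb{F}}_p$, where a statement about very general hypersurfaces would be empty. Our bounds are polynomial in $n$, while Ein's bound over $\mathbb{C}$ is linear. We do not determine the optimal degree.

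\subsection{Earlier Work in Brief}
The closest results are the following.
\begin{enumerate}
\item In \cite{Ein88,Ein91}, following Clemens \cite{Clemens}, Ein treated very general complex hypersurfaces of degree $d\ge2n$ in $\PP^n$. Voisin \cite{Voisin} and Pacienza \cite{Pacienza} lowered the bound. For recent work on curves, see \cite{LouZhao,GenusBounds}.
\item Over $\mathbb{C}$, Zariski open statements come from jet differentials. Hyperbolicity of general hypersurfaces and their complements is due to Siu \cite{Siu15}, Brotbek \cite{Brotbek}, and Brotbek--Deng \cite{BrotbekDeng}. B\'erczi and Kirwan \cite{BercziKirwan} obtained a polynomial bound in $\PP^n$. The passage from jet differentials to general type is a theorem of Campana and P\u{a}un \cite{CampanaPaun}, which is a result in characteristic zero.
\item In \cite{RiedlWoolf}, Riedl and Woolf proved that a very general hypersurface of degree $d\ge2n-1$ in $\PP^n$ contains no rational curves in characteristic $p$. In Section 4 of that paper, they identify inseparable base change as the obstacle to using the methods of Ein and Voisin.
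\item In \cite{Cadorel}, Cadorel studied Hasse--Schmidt jet differentials over arbitrary fields and their relation to algebraic hyperbolicity.
\end{enumerate}
We know of no earlier answer to Question \ref{the problem}, with any bound on the degree.

\subsection{What Is a Flow? Why Is a Vector Field Not Enough?}

We need to differentiate $n$ times, and $n$ may exceed $p$. For this we use truncated Hasse--Schmidt derivations, see \cite{Vojta}. We give them a shorter name.

\begin{defin}[Flow]\label{flow}
Let $Y$ be a normal variety. A \emph{flow} on $Y$ is a homomorphism of $k$-algebras
\[
\Phi=\sum_{j=0}^n s^j\partial_j:\ k(Y)\to k(Y)[s]/(s^{n+1}),\qquad \partial_0=\op{id}.
\]
Its poles are \emph{bounded by} an effective divisor $E$ if $\partial_j(\cO_Y)\subset\cO_Y(jE)$ for all $j$.
\end{defin}

The operator $\partial_1$ is a rational vector field. In characteristic zero, every vector field gives a flow with the same bound on the poles, by $\partial_j=\partial_1^j/j!$. This formula is not available for $j\ge p$, and the higher operators can see more than the first one does.

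\begin{example}\label{cusps}
Let $2<p\le n$. The curves $y^2-x^p=\text{const}$ fill the plane, and each has a cusp on the line $y=0$. The flow along these curves with $\Phi(x)=x+s$ satisfies
\[
\Phi(y)=\sqrt{y^2+s^p}=y+\frac{s^p}{2y}+\cdots.
\]
The vector field $\partial_1=\partial/\partial x$ has no zeros and no poles. The cusps first appear as a pole of $\partial_p$.
\end{example}

\subsection{The Flow Inequality}

Let $H$ be the hyperplane class. Theorem \ref{main} is deduced from the following statement.

\begin{thm}[Informal version of Theorem \ref{flow inequality}]
Let $X$ be general, and let $f:Y\to X$ be a morphism. If a flow on $Y$ has poles bounded by $E$ and $df(\partial_1)\ne0$, then $E$ is at least about $(d/n^4)f^*H$.
\end{thm}

The proof has two parts. First, suppose that a family of jets is fixed in advance, and impose on it the vanishing of a generic form. An inequality between Chern classes then produces a differential equation with a very negative twist. Second, the jets of a potential counterexample are not fixed in advance, because they depend on $F$. We remove this dependence by writing
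\[
F=G+Q_1P_1+\cdots+Q_nP_n
\]
with $Q_i$ of low degree, and by treating the jets of the $Q_i$ as new coordinates.

The first part follows the use of Siu's inequality by Diverio \cite{Diverio}. The second is modelled on the Grassmannian technique of Riedl and Yang \cite{RiedlYang}, in which each new variable lowers a codimension. Here we apply that principle to jets, and the ambient variety $V$ stays fixed.

\subsubsection*{Conventions}
\begin{itemize}
\item We fix $k$ and $V\subset\PP^N$ as in Theorem \ref{main}. Varieties are integral. We write $S_a$ for the space of forms of degree $a$ on $\PP^N$. All pullbacks of $H$ are denoted by $H$.
\item A morphism $f:Y\to V$ is \emph{generically finite} if $k(Y)/k(f(Y))$ is finite. It is \emph{separable} if this extension is separable.
\item For Weil $\mathbb{Q}$-divisors on a normal variety, $D_1\succeq D_2$ means that $D_1-D_2$ is $\mathbb{Q}$-linearly equivalent to an effective divisor. This can be checked on a \emph{big} open subset, that is, one whose complement has codimension at least two.
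\end{itemize}

\subsubsection*{Plan of the paper}
\begin{itemize}
\item Section \ref{preliminaries} collects facts about jets and proves three tools.
\item Section \ref{jets} constructs differential equations for families of jets on $V$.
\item Section \ref{flows} proves the flow inequality.
\item Section \ref{canonical} constructs flows with poles controlled by $K_Y$ and proves Theorem \ref{main}.
\end{itemize}

\section{Preliminaries}\label{preliminaries}

\subsection{Regularity and Jets}

We use the following theorem of Mumford \cite[Lecture 14]{Mumford}. It holds over any field, and the version below follows by pushing forward to projective space.

\begin{thm}[Castelnuovo--Mumford Regularity]\label{regularity}
Let $\cO(1)$ be an ample and globally generated line bundle on a projective variety. Let $\cM$ be a coherent sheaf that is $a$-regular, which means that $H^i(\cM(a-i))=0$ for $i>0$.

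Then $\cM$ is $(a+1)$-regular, $\cM(a)$ is globally generated, and the multiplication map $H^0(\cM(a))\otimes H^0(\cO(1))\to H^0(\cM(a+1))$ is surjective.
\end{thm}

\begin{defin}[Jet]
A \emph{jet} is a closed immersion $\xi:\op{Spec}k[s]/(s^{n+1})\to V$. We write $\cO_\xi(a)$ for the $(n+1)$-dimensional space of sections of $\xi^*\cO(a)$, and $I_a(\xi)$ for the kernel of the restriction $S_a\to\cO_\xi(a)$.
\end{defin}

Since $V$ is smooth, the jets form a smooth variety of dimension $n(n+1)$.

\begin{lemma}\label{ideal of a jet}
Let $\xi$ be a jet. Then $S_a\to\cO_\xi(a)$ is surjective for $a\ge n$, and $S_1\cdot I_a(\xi)=I_{a+1}(\xi)$ for $a\ge n+1$.
\end{lemma}

\begin{proof}
Choose linear forms $\ell_0,\ell_1$ such that $\ell_0$ is invertible on $\xi$ and $\ell_1/\ell_0$ generates the ideal $(s)$. The forms $\ell_0^{a-j}\ell_1^j$ with $0\le j\le n$ restrict to a basis of $\cO_\xi(a)$. It follows that the ideal sheaf of $\xi$ in $\PP^N$ is $(n+1)$-regular, and Theorem \ref{regularity} gives the second claim.
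\end{proof}

\subsection{Principal Parts}

Let $\cP_a$ be the bundle of principal parts of order $n$ of $\cO_{\PP^N}(a)$, restricted to $V$. Its fibre at $x$ is $\cO(a)\otimes\cO_{\PP^N}/\fm_x^{n+1}$. Every form in $S_a$ gives a section of $\cP_a$ by Taylor expansion.

\begin{lemma}\label{principal parts}
Let $a\ge2n$. Then $S_a$ generates $\cP_a$, and $\cP_a\otimes\cO(2n-a)$ is globally generated.
\end{lemma}

\begin{proof}
We may work on $\PP^N$. On the chart $x_i\ne0$, the forms $x_i^{a-n}G$ with $G\in S_n$ give all polynomials of degree at most $n$. So their Taylor expansions generate $\cP_a$ there. Locally, we have
\[
(x_i+h)^{a-n}\equiv\sum_{j=0}^n\binom{a-n}{j}x_i^{a-n-j}h^j \pmod{h^{n+1}}.
\]
Hence these sections of $\cP_a$ are divisible by $x_i^{a-2n}$. The quotients are global sections of $\cP_a\otimes\cO(2n-a)$, and they generate it on the same chart.
\end{proof}

\subsection{Tool: A Chern Class Inequality}

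\begin{lemma}\label{chern}
Let $Z$ be a projective variety with a morphism to $V$. Let $\cE_0$ be a globally generated bundle on $Z$ of rank $\rho\ge n$, and let $D=\dim Z-\rho\ge1$. Let $A$ be a globally generated line bundle, let $b\ge0$ be an integer, and put $\cE=\cE_0\otimes\cO(bH)$. Then
\[
b\,H\cdot A^{D-1}\cdot c_\rho(\cE)\ \le\ c_1(\cE_0)\cdot A^{D-1}\cdot c_\rho(\cE).
\]
\end{lemma}

\begin{proof}
Put $c_j=c_j(\cE_0)$. For $j\ge1$, the class $c_1c_{j-1}-c_j$ is zero or a Schur polynomial of $\cE_0$. Schur polynomials of a globally generated bundle are represented by nonnegative cycles in any characteristic \cite[Example 12.1.7]{Fulton}. So this class has nonnegative degree against products of $H$ and $A$.

Since $H^{n+1}=0$, we have $c_\rho(\cE)=\sum_{i=0}^n b^iH^ic_{\rho-i}$. After multiplying by $A^{D-1}$, we get
\[
bH\,c_\rho(\cE)=\sum_{i=1}^{n}b^iH^ic_{\rho-i+1}
\ \le\ c_1\sum_{i=1}^nb^iH^ic_{\rho-i}\ \le\ c_1\,c_\rho(\cE).
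\]
The first inequality uses $\rho-i+1\ge1$, which holds because $\rho\ge n$.
\end{proof}

\subsection{Tool: Siu's Inequality}

The next lemma is from \cite{Siu93}. We need it over a field that is not algebraically closed, so we recall the argument.

\begin{lemma}\label{siu}
Let $W$ be an integral projective scheme of dimension $D\ge1$ over an infinite field. Let $A$ be ample, let $H$ be globally generated, and let $\theta\ge0$ be rational. If $A^D>D\theta\,A^{D-1}\cdot H$, then a positive multiple of $A-\theta H$ has a nonzero section.
\end{lemma}

\begin{proof}
Choose a divisor $W_1\in|H|$ and a section of $H$ that vanishes at no associated point of $W_1$. Multiplication by this section shows that $h^0(W_1,\nu A-jH)\le h^0(W_1,\nu A)$ for $j\ge0$. If $\nu\theta$ is an integer, then subtracting $W_1$ repeatedly gives
\begin{align*}
h^0(W,\nu A-\nu\theta H)&\ge h^0(W,\nu A)-\nu\theta\,h^0(W_1,\nu A)\\
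&=\frac{\nu^D}{D!}\left(A^D-D\theta\,A^{D-1}\cdot H\right)+O(\nu^{D-1}).\qedhere
\end{align*}
\end{proof}

\subsection{Tool: A Growth Lemma}

The following lemma takes the place of generic smoothness. Its proof compares dimensions of varieties and never uses tangent spaces.

\begin{lemma}[Growth]\label{growth}
Let $\xi$ be a jet, and put $I_a=I_a(\xi)$. Let $C\subset S_d$ be a closed subvariety, and let $n<\delta\le d$.

Then there is a form $P\in S_{d-\delta}$ such that
\[
\dim\overline{C+PI_\delta}\ \ge\ \min\left(\dim C+\delta-n,\ \dim\overline{C+I_d}\right).
\]
\end{lemma}

\begin{proof}
For $n<a\le d$ and a tuple $\ell=(\ell_1,\ldots,\ell_{d-a})$ of linear forms, consider the irreducible variety
\[
C(\ell)=\overline{C+\ell_1\cdots\ell_{d-a}I_a}.
\]
Let $e_a$ be the maximum of $\dim C(\ell)$. By semicontinuity of fibre dimension, it is attained on a dense open subset $U_a\subset S_1^{d-a}$. Put $e_n=\dim C$. Deleting an entry of $\ell$ can only enlarge $C(\ell)$, so
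\[
e_n\le e_{n+1}\le\cdots\le e_d=\dim\overline{C+I_d}.
\]
It suffices to prove that $e_a=e_{a+1}$ implies $e_a=e_d$.

Suppose that $e_n=e_{n+1}$. Then $C$ is stable under translation by every subspace $\ell_1\cdots\ell_{d-n-1}I_{n+1}$. These subspaces span $I_d$ by Lemma \ref{ideal of a jet}, so $C=C+I_d$.

Suppose that $e_a=e_{a+1}$ with $a>n$. For $\ell\in U_a$, deleting any one entry leaves $C(\ell)$ unchanged, since the dimension cannot grow. Hence $C(\ell)=C(\ell')$ whenever $\ell,\ell'\in U_a$ differ in one entry. Any two points of $U_a$ can be joined to a general third point by changing one entry at a time inside $U_a$. So $C(\ell)$ is a single variety $C'$ for all $\ell\in U_a$. It is stable under translation by $\ell_1\cdots\ell_{d-a}I_a$ for every $\ell\in U_a$. As $U_a$ is dense, these subspaces span $S_{d-a}I_a=I_d$. Therefore $C'\supset C+I_d$, and $e_a=e_d$.
\end{proof}

\section{Jets on the Ambient Variety}\label{jets}

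In this section, $d>4n+1$, and we put
\[
\delta=2n+1,\qquad b=d-4n-1,\qquad \theta=\frac{b}{2n(n+1)}.
\]
We also fix a \emph{type} $\iota\in\{0,1\}$ and put $\rho=n+1-\iota$. Type $0$ will be used for maps to the hypersurface, and type $1$ for the logarithmic case.

\subsection{Kernel Bundles}

Consider the vector space and the bundle
\[
T=S_d\oplus S_{d-\delta}^{\oplus n},\qquad \cP=\cP_d\oplus\cP_{d-\delta}^{\oplus n}.
\]
By Lemma \ref{principal parts}, the space $T$ generates $\cP$, and $\cP\otimes\cO(-b)$ is globally generated.

Let $\GG\to V$ be the Grassmann bundle of rank $\rho$ quotients of $\cP$, and let $\cE$ be the universal quotient. Then $\cE_0=\cE\otimes\cO(-bH)$ is globally generated. The class
\[
A=c_1(\cE_0)+H
\]
is ample, because generators of $\cP\otimes\cO(-b)$ embed $\GG$ in the product of $V$ and a Grassmannian.

\begin{defin}[Kernel Bundle]
For a closed subvariety $Z\subset\GG$, let $\KK_Z\subset Z\times T$ be the total space of the kernel of the surjection $T\otimes\cO_Z\to\cE|_Z$.
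\end{defin}

\begin{prop}[Sections on Kernel Bundles]\label{sections}
Let $Z\subset\GG$ be a closed subvariety with $\dim Z-\rho\le2n(n+1)$. Assume that $\KK_Z\to T$ is dominant.

Then a positive multiple of $A-\theta H$ has a nonzero section on $\KK_Z$.
\end{prop}

\begin{proof}
Let $W$ be the generic fibre of $\KK_Z\to T$. It is an integral projective scheme over $k(T)$ of dimension $D=\dim Z-\rho$. Since $T$ is affine, a section on $W$ extends to $\KK_Z$ after clearing denominators. The case $D=0$ is trivial, so let $D\ge1$.

The subbundle $\KK_Z$ is the zero scheme of the tautological section of $\cE$ on $Z\times T$. This section is regular, as it is locally given by $\rho$ of the fibre coordinates. Therefore the class of $W$ in $Z_{k(T)}$ is $c_\rho(\cE)$. Lemma \ref{chern} gives
\[
(b+1)\,H\cdot A^{D-1}\le A^D\qquad\text{on }W.
\]
We have $A^D>0$ and $D\theta\le b$. So Lemma \ref{siu} applies.
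\end{proof}

\subsection{Moving a Family of Jets}

\begin{defin}[Marked Jet]
A \emph{marked jet} is a pair $(\xi,w)$, where $\xi$ is a jet and $w\subset\cO_\xi(d)$ is a subspace of dimension $\iota$. Let $J$ be the variety of marked jets, and let
\[
\mathcal{I}=\{(\xi,w,F)\in J\times S_d:\ F|_\xi\text{ spans }w\}.
\]
\end{defin}

The set $\mathcal{I}$ is locally closed. We have $\dim J=n(n+1)+\iota n$, so for both types
\begin{equation}\label{dimension of J}
\dim J-\rho\le n(n+1).
\end{equation}

Let $(\xi,w)$ be a marked jet at a point $x$, and let $Q=(Q_1,\ldots,Q_n)\in S_\delta^n$. The linear map
\[
T\to\cO_\xi(d)/w,\qquad (G,P_1,\ldots,P_n)\mapsto\Big(G+\sum_iQ_iP_i\Big)\Big|_\xi
\]
is surjective and factors through the fibre of $\cP$ at $x$. It defines a point $\zeta(\xi,w,Q)\in\GG$, which depends on $Q$ only through the restrictions $Q_i|_\xi$. We obtain a morphism
\begin{align*}
\Psi:\ \mathcal{I}\times S_\delta^n\times S_{d-\delta}^n&\to\KK_\GG,\\
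(\xi,w,F,Q,P)&\mapsto\Big(\zeta(\xi,w,Q),\ \big(F-\textstyle\sum_iQ_iP_i,\ P\big)\Big).
\end{align*}

\begin{prop}[Moving]\label{moving}
Let $B\subset\mathcal{I}$ be a closed subvariety that dominates $S_d$ and is stable under rescaling $F$.

Then the closure of $\Psi(B\times S_\delta^n\times S_{d-\delta}^n)$ is a kernel bundle $\KK_Z$, and $Z$ satisfies the assumptions of Proposition \ref{sections}.
\end{prop}

\begin{proof}
Let $Z$ be the closure of the set of points $\zeta(\xi,w,Q)$, where $(\xi,w)$ lies in the image of $B$ in $J$ and $Q\in S_\delta^n$. It is irreducible. The restrictions $Q_i|_\xi$ depend on $n(n+1)$ parameters, so \eqref{dimension of J} gives $\dim Z-\rho\le2n(n+1)$. Taking $Q=0$ shows that $\KK_Z$ dominates $T$. It remains to prove that the image of $\Psi$ is dense in the fibre of $\KK_Z$ over each point $\zeta(\xi,w,Q)$.

\textbf{Step 1: The forms over one marked jet.} Fix $(\xi,w)$ in the image of $B$, and put $I_a=I_a(\xi)$. The subspace
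\[
M=\{F\in S_d:\ F|_\xi\in w\}
\]
has codimension $\rho$. Let $C\subset M$ be the closure of an irreducible component of the fibre of $B$ over $(\xi,w)$. Then
\[
\dim C\ge\dim B-\dim J\ge\dim S_d-\dim J.
\]
By \eqref{dimension of J}, the codimension of $C$ in $M$ is at most $n(n+1)$. Moreover, $C$ is a cone and contains a form whose restriction spans $w=M/I_d$. Hence $C+I_d=M$.

\textbf{Step 2: Filling $M$.} Apply Lemma \ref{growth} $n$ times. Each application either reaches $M$ or raises the dimension by at least $\delta-n=n+1$. We obtain $P_1,\ldots,P_n$ such that $C+\sum_iP_iI_\delta$ is dense in $M$. Consider the morphism
\[
C\times I_\delta^n\times S_{d-\delta}^n\to M\times S_{d-\delta}^n,\qquad
(F,Q',P)\mapsto\Big(F-\sum_iQ'_iP_i,\ P\Big).
\]
It is dominant over one point of $S_{d-\delta}^n$. So it has a nonempty fibre of dimension $\dim(C\times I_\delta^n)-\dim M$. Its source is irreducible, and therefore it is dominant.

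\textbf{Step 3: Filling the kernel.} Fix $Q\in S_\delta^n$. Replacing $Q$ by $Q+Q'$ with $Q'\in I_\delta^n$ does not change $\zeta(\xi,w,Q)$. The fibre of $\KK_Z$ over this point is the image of $M\times S_{d-\delta}^n$ under the linear map
\[
(F',P)\mapsto\Big(F'-\sum_iQ_iP_i,\ P\Big).
\]
By Step 2, the points $\Psi(\xi,w,F,Q+Q',P)$ with $(\xi,w,F)\in B$ are dense in this fibre.
\end{proof}

\section{Flows on Varieties}\label{flows}

Let $F\in S_d$ and $X_F=V\cap\{F=0\}$. Let $f:Y\to V$ be a morphism from a normal projective variety. We define the type $\iota$ and a divisor $\Delta$ on $Y$ by
\[
(\iota,\Delta)=
\begin{cases}
(0,\,0)&\text{if }f(Y)\subset X_F,\\
(1,\,f^{-1}(X_F)_{\mathrm{red}})&\text{otherwise.}
\end{cases}
\]

\subsection{The Jets of a Flow}

Let $d>4n+1$. Let $\Phi$ be a flow on $Y$ with poles bounded by $E$, and assume that $df(\partial_1)\ne0$. For $y$ in a dense open subset $Y'\subset Y$, the flow gives a morphism $\op{Spec}k[s]/(s^{n+1})\to Y$ centred at $y$ whose composition with $f$ is a jet $\xi_y$. Let $w_y$ be the span of $F|_{\xi_y}$. After shrinking $Y'$, it has dimension $\iota$, and we get a morphism
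\[
Y'\to\mathcal{I},\qquad y\mapsto(\xi_y,w_y,F).
\]
For $Q\in S_\delta^n$, put $\phi_Q(y)=\zeta(\xi_y,w_y,Q)$. As $\GG$ is projective, $\phi_Q$ extends to a big open subset of $Y$.

The next estimate is a degree count for a Wronskian of Hasse derivatives, in the manner of \cite{StohrVoloch}.

\begin{lemma}\label{wronskian}
For every $Q\in S_\delta^n$, we have
\[
\phi_Q^*A\ \preceq\ \binom{n+1}{2}E+n\Delta+\big((n+1)(4n+1)+1\big)H.
\]
\end{lemma}

\begin{proof}
We work on a smooth big open subset $Y^\circ$ on which $\phi_Q$ is defined, and we may shrink it in codimension two. Consider the sheaf of algebras
\[
\cO_\Phi=\bigoplus_{j=0}^n\cO(jE)\,s^j,\qquad s^{n+1}=0.
\]
By the bound on its poles, $\Phi$ defines a morphism $\tau:\op{Spec}\cO_\Phi\to Y$. Put $\cO_\Phi(a)=\tau^*f^*\cO(a)$, and regard it as a bundle on $Y^\circ$ through the projection $\op{Spec}\cO_\Phi\to Y^\circ$. Its filtration by powers of $s$ has quotients $\cO(aH+jE)$. Hence
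\[
c_1(\cO_\Phi(d))=(n+1)dH+\binom{n+1}{2}E.
\]

Let $\cW\subset\cO_\Phi(d)$ be the saturation of the subsheaf spanned by the section $\tau^*f^*F$. We may assume that it is a subbundle. In type $0$ it is zero. In type $1$ it is the line bundle attached to the divisor of zeros of this section. Let $z$ be a uniformizer at a prime divisor along which $f^*F$ vanishes to order $a>n$. Then $\Phi(z)=z+\epsilon$ with $\epsilon\in\cO_\Phi$ and $\epsilon^{n+1}=0$, so $\Phi(z)^a$ is divisible by $z^{a-n}$. It follows that $c_1(\cW)\succeq dH-n\Delta$. For both types, we get
\[
c_1(\cO_\Phi(d)/\cW)\ \preceq\ \rho\,dH+\binom{n+1}{2}E+n\Delta.
\]

The morphism $\tau$ and the projection agree modulo an ideal whose $(n+1)$-st power is zero. So there are $\cO_{Y^\circ}$-linear maps $f^*\cP_a\to\cO_\Phi(a)$. Together with multiplication by the $\tau^*f^*Q_i$, they give a map
\[
f^*\cP\to\cO_\Phi(d)/\cW.
\]
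At a general point $y$, this is the quotient $\phi_Q(y)$. The target is torsion-free, so the map factors through an injection $\phi_Q^*\cE\to\cO_\Phi(d)/\cW$ of bundles of rank $\rho$. Thus the bound above also holds for $\phi_Q^*c_1(\cE)$. Finally, $A=c_1(\cE)-\rho bH+H$, and $\rho(d-b)\le(n+1)(4n+1)$.
\end{proof}

\subsection{The Flow Inequality}

From now on, we put
\[
\lambda=\frac{d}{n^2(n+1)^2}-10.
\]

\begin{thm}[Flow Inequality]\label{flow inequality}
Let $\lambda>0$. There is a dense open subset $U\subset S_d$ with the following property. Let $F\in U$. Let $f:Y\to V$ be a morphism from a normal projective variety. Let $\Phi$ be a flow on $Y$ with poles bounded by $E$ and with $df(\partial_1)\ne0$. Then
\[
E+\Delta\ \succeq\ \lambda H.
\]
\end{thm}

\begin{proof}
Call $(F,Y,f,\Phi,E)$ a \emph{counterexample} if $F\in S_d$, the other data are as in the statement, and the inequality fails. Suppose that the forms occurring in counterexamples are Zariski dense in $S_d$. Then this holds for the counterexamples of one type $\iota$, and we consider only those.

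\textbf{Step 1: One family of jets.} A counterexample gives an irreducible subset of $\mathcal{I}$, namely
\[
\Gamma=\{(\xi_y,w_y,cF):\ y\in Y',\ c\in k^*\}.
\]
The closure of the union of all these subsets has an irreducible component $B$ that dominates $S_d$. It is stable under rescaling $F$, because $k^*$ is connected. Each $\Gamma$ lies in some component, so a $\Gamma$ that meets $B$ outside the other components lies in $B$. Therefore the subsets $\Gamma$ contained in $B$ are dense in $B$.

\textbf{Step 2: A section that does not vanish on some counterexample.} By Proposition \ref{moving}, the variety $B\times S_\delta^n\times S_{d-\delta}^n$ dominates a kernel bundle $\KK_Z$. By Proposition \ref{sections}, a positive multiple of $A-\theta H$ has a nonzero section $\sigma$ on $\KK_Z$. By Step 1, there are a counterexample with $\Gamma\subset B$, a point $y\in Y'$, and $c,Q,P$ such that $\sigma$ does not vanish at $\Psi(\xi_y,w_y,cF,Q,P)$.

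The vector $t=(cF-\sum_iQ_iP_i,P)\in T$ does not depend on $y$. So $(\phi_Q,t)$ maps a big open subset of $Y$ to $\KK_Z$, and the pullback of $\sigma$ is nonzero. This shows that $\phi_Q^*A\succeq\theta H$.

\textbf{Step 3: The contradiction.} By Lemma \ref{wronskian},
\[
\binom{n+1}{2}E+n\Delta\ \succeq\ \big(\theta-(n+1)(4n+1)-1\big)H.
\]
Divide by $\binom{n+1}{2}$. The coefficient of $\Delta$ becomes at most $1$, and the coefficient of $H$ becomes
\[
\frac{d}{n^2(n+1)^2}-\left(\frac{4n+1}{n^2(n+1)^2}+8+\frac2n+\frac{2}{n(n+1)}\right).
\]
For $n\ge2$, the bracket is at most $\frac14+8+1+\frac13<10$. Thus $E+\Delta\succeq\lambda H$ holds for our counterexample, which is absurd.
\end{proof}

\section{Canonical Divisors}\label{canonical}

Throughout this section, $Y$ is a normal projective variety of dimension $m\ge1$.

\subsection{Flows from Separating Divisors}

\begin{defin}[Separating Divisor]
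A Weil divisor $L$ on $Y$ is \emph{separating} if $\cO_Y(L)$ has nonzero sections $s_0,\ldots,s_m$ such that the functions $t_i=s_i/s_0$, $1\le i\le m$, form a separating transcendence basis of $k(Y)/k$.
\end{defin}

For instance, $H$ is separating if $f:Y\to V$ is generically finite and separable. Example \ref{cusps} shows that we have to bound the poles of all the operators $\partial_j$, and not only those of $\partial_1$. We do this with the standard Newton iteration.

\begin{lemma}\label{flows exist}
Let $L$ be a separating divisor on $Y$. Let $f:Y\to V$ be a morphism with $df\ne0$.

Then there is a flow with $df(\partial_1)\ne0$ whose poles are bounded by a divisor
\[
E\preceq2\big(K_Y+(m+1)L\big).
\]
\end{lemma}

\begin{proof}
The sections $s_0,\ldots,s_m$ define a separable dominant map $\pi:Y\dashrightarrow\PP^m$, which is a morphism on a smooth big open subset. Its Jacobian determinant defines an effective divisor
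\[
R\sim K_Y+(m+1)\pi^*\cO(1)\preceq K_Y+(m+1)L.
\]
The derivations $\partial/\partial t_i$ form a basis of the rational vector fields on $Y$. So we may assume that $df(\partial/\partial t_1)\ne0$. The substitution $t_1\mapsto t_1+s$, fixing the other $t_i$, extends uniquely to a flow $\Phi$ on $Y$, by separability. It has $\partial_1=\partial/\partial t_1$. We show that its poles are bounded by $E=2R$.

Let $O$ be the local ring of a prime divisor of $Y$. Choose a standard affine chart of $\PP^m$ that contains the image of its generic point, and let $v=(v_1,\ldots,v_m)\in O^m$ be the coordinates of this chart. Translation in $t_1$ extends to an action of the additive group on all of $\PP^m$. Hence the entries of $\Phi(v)$ lie in $O[s]/(s^{n+1})$.

Choose \'etale coordinates $y_1,\ldots,y_m\in O$. They give a Taylor homomorphism
\[
O\to O[[h_1,\ldots,h_m]],\qquad a\mapsto a(y+h).
\]
Let $\mathsf{J}=(\partial v_i/\partial y_j)$. Then $r=\det\mathsf{J}$ is a local equation of $R$. Put $u=s/r^2$ and $O'=O[u]/(u^{n+1})$. We can write $\Phi(v)-v=r^2u\beta$ with $\beta\in(O')^m$. For $\eta\in(uO')^m$, we have
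\[
v(y+r\eta)-v=r\,\mathsf{J}\eta+r^2q(\eta),
\]
where $q$ has coefficients in $O$ and only terms of degree at least two. The equation
\[
\eta=\op{adj}(\mathsf{J})\big(u\beta-q(\eta)\big)
\]
has a solution in $(uO')^m$, obtained by iteration, since $u$ is nilpotent. Multiplying it by $r\mathsf{J}$ gives $v(y+r\eta)=\Phi(v)$.

So $a\mapsto a(y+r\eta)$ defines a flow that agrees with $\Phi$ on $k(v)=k(t_1,\ldots,t_m)$. By uniqueness, it equals $\Phi$. Therefore $\Phi(O)\subset O'$, which means that $\partial_j(O)\subset r^{-2j}O$.
\end{proof}

\subsection{Separating Divisors from Inseparable Morphisms}

If $f$ is inseparable, then the linear forms on $V$ do not give a separating transcendence basis. The trace of Frobenius supplies a replacement. The argument is the one behind the results of Smith \cite{Smith} and Keeler \cite{Keeler} on Fujita's conjecture for globally generated line bundles.

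\begin{lemma}\label{adjoint is separating}
Let $\op{char}k=p>0$, and let $f:Y\to V$ be generically finite. Then $K_Y+(m+2)H$ is separating.
\end{lemma}

\begin{proof}
Let $g:Y\to Y_1$ be the birational morphism in the Stein factorization of $f$. The line bundle $\cO(1)=\cO(H)$ is ample and globally generated on $Y_1$. Put $\omega=g_*\cO_Y(K_Y)$. Let $y\in Y_1$ be a smooth closed point near which $g$ is an isomorphism.

Let $\op{Fr}$ be the absolute Frobenius. The iterated Cartier operator on the smooth locus of $Y$ extends to the reflexive sheaf $\cO_Y(K_Y)$. It gives maps $\op{Fr}^e_*\omega\to\omega$ that are surjective near $y$. Put $\cM=(\op{Fr}^e_*\omega)(m+1)$. For large $e$ and $1\le i\le m$, Serre vanishing gives
\[
H^i(\cM(-i))=H^i\big(\omega(p^e(m+1-i))\big)=0.
\]
So $\cM$ is $0$-regular. By Theorem \ref{regularity}, it is globally generated and $1$-regular. The sequence
\[
0\to\fm_y\cM\to\cM\to\cM/\fm_y\cM\to0
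\]
is then exact on global sections, and it shows that $\fm_y\cM$ is $1$-regular as well.

Thus $\cM(1)$ and $\fm_y\cM(1)$ are globally generated. Near $y$, they surject onto $\omega(m+2)$ and $\fm_y\omega(m+2)$. So $\omega(m+2)$ has a section $s_0$ that does not vanish at $y$, and sections $s_1,\ldots,s_m$ such that the $s_i/s_0$ are local parameters at $y$. These functions form a separating transcendence basis.
\end{proof}

\subsection{Lower Bound for Canonical Divisors}

\begin{thm}[Canonical Divisor Inequality]\label{canonical inequality}
Let $\lambda>0$, and let $F$ belong to the open set $U$ of Theorem \ref{flow inequality}. Let $f:Y\to V$ be generically finite.
\begin{enumerate}
\item If $f$ is separable, then $K_Y+\Delta\succeq\left(\dfrac{\lambda}{2}-m-1\right)H$.
\item If $df\ne0$, then $K_Y+\Delta\succeq\left(\dfrac{\lambda}{2(m+2)}-m-1\right)H$.
\end{enumerate}
\end{thm}

\begin{proof}
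For every separating divisor $L$, Lemma \ref{flows exist} and Theorem \ref{flow inequality} give
\[
2K_Y+2(m+1)L+\Delta\succeq\lambda H.
\]
For (1), take $L=H$. In characteristic zero, (2) follows from (1). In characteristic $p$, take $L=K_Y+(m+2)H$, which is separating by Lemma \ref{adjoint is separating}. Then
\[
2(m+2)\big(K_Y+(m+1)H\big)+\Delta\succeq\lambda H.
\]
In both cases, divide by the coefficient of $K_Y$ and use that $\Delta$ is effective.
\end{proof}

\subsection{Application: General Type}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to the case $df\ne0$. If $df=0$, then the characteristic is $p>0$ and $f^*k(f(Y))\subset k(Y)^p$. As $Y$ is normal, $f$ factors through the relative Frobenius $Y\to Y^{(p)}$. The projection $Y^{(p)}\to Y$ is an isomorphism of schemes over an automorphism of $k$. It identifies the canonical classes and the divisors $\Delta$. So we may replace $Y$ by $Y^{(p)}$. This divides the degree of $Y$ over $f(Y)$ by $p^m$, and therefore the process stops.

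For $n\ge2$, we have
\[
(n+1)^4>n^2\big((n+1)(n+2)+5\big),\qquad 3(n+1)^3>n^2(2n+12).
\]
Hence $d\ge2(n+1)^6$ implies $\lambda>2(n+1)(n+2)$, and $d\ge3(n+1)^5$ implies $\lambda>2(n+1)$. Since $m\le n$, Theorem \ref{canonical inequality} gives $K_Y+\Delta\succeq\varepsilon H$ with $\varepsilon>0$. The class $H$ is big on $Y$, because $f$ is generically finite.
\end{proof}

\begin{cor}\label{consequences}
Let $d\ge2(n+1)^6$, and let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Every positive-dimensional variety with a generically finite rational map to $X$ is of general type. In particular, this holds for the subvarieties of $X$ and for all their purely inseparable covers.
\item Every morphism from an abelian variety to $X$ is constant.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), let $Y_0$ be a normal projective model of the variety, and let $Y$ be the normalization of the graph of $Y_0\dashrightarrow X$. Then $K_Y$ is big by Theorem \ref{main}, and so is its pushforward $K_{Y_0}$.

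For (2), a nonconstant morphism would be nonconstant on some translate of a simple abelian subvariety. A nonzero effective divisor on a simple abelian variety is ample, so the morphism would be finite on this translate. This contradicts (1).
\end{proof}

\begin{question}
Does Theorem \ref{main} hold in positive characteristic with a bound on $d$ that is linear in $n$? Do inseparable morphisms really require a higher degree than separable ones?
\end{question}

\end{document}
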